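\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

\title{Unbounded $\tau$-torsion in the motivic stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
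We show that the $p$-complete motivic stable homotopy groups over $\C$ contain $\tau$-torsion of every order, at every prime $p$. For each $t\geq 2$, we construct an element that is annihilated by a power of $\tau$, although none of its powers is annihilated by $\tau^r$ for $r\leq p^t/10$. We deduce that the classical Adams-Novikov spectral sequence of every non-zero finite $p$-local spectrum has arbitrarily long differentials. We also show that the cohomology of the mod $2$ motivic Steenrod algebra contains $\tau$-torsion of every order.
\end{abstract}

\maketitle

\section{Introduction}

The stable homotopy groups of spheres are computed with spectral sequences, and most of the difficulty lies in the differentials. Motivic homotopy theory over $\C$ records the Adams-Novikov differentials as torsion. A classical differential $d_{2r+1}$ corresponds to an element of the motivic stable homotopy ring $\pi_{*,*}$ of \emph{$\tau$-order} $r$, meaning that $\tau^r$ is the smallest power of $\tau$ that annihilates it.

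Isaksen \cite{I} computed the $2$-complete groups $\pi_{*,*}$ through the 59-stem, and from them the Adams-Novikov differentials in the same range. He found, for instance, an element of $\tau$-order $4$ in the 55-stem, and thus a $d_9$. At the start of \cite[Chapter 2]{I}, following \cite{DI}, he asked for elements of large $\tau$-order, both in homotopy and in the cohomology of the motivic Steenrod algebra. The computation has since been carried to the 90-stem \cite{IWX}, and many further Adams differentials have been found by machine \cite{LWX}. However, no calculation in a finite range can decide whether the $\tau$-orders are bounded.

We prove that they are not.

\begin{thm}\label{thm:main}
Let $p$ be a prime, let $t\geq 2$, and let $q=p^t$. There is an element $\omega_t$ of the $p$-complete ring $\pi_{*,*}$, in a degree that is a positive multiple of $(2q(q-1)-2,\,q(q-1))$, such that:
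\begin{enumerate}
\item some power of $\tau$ annihilates $\omega_t$.
\item $\tau^r\omega_t^n$ is non-zero for all $n\geq 1$ and all $0\leq r\leq q/10$.
\end{enumerate}
In particular, every positive integer occurs as a $\tau$-order in infinitely many stems.
\end{thm}

\begin{thm}\label{thm:finite}
Let $X$ be a non-zero finite $p$-local spectrum. The Adams-Novikov differential $d_r$ for $X$ is non-zero for infinitely many $r$.
\end{thm}

\begin{thm}\label{thm:Ext}
For each $t\geq 2$, the cohomology of the mod $2$ motivic Steenrod algebra over $\C$ contains a $\tau$-power torsion element whose powers all have $\tau$-order at least $2^{t-1}$.
\end{thm}

These results do not enlarge the range in which the stable stems are completely known. We have no bound on the multiple that occurs in the degree of $\omega_t$, and no upper bound on its $\tau$-order.

\subsection{The program}
The power series $x+ax^q$ with $a^q=0$ form a group scheme $H_t$ of automorphisms of the additive formal group over $\F_p$. This gives a ring map from the Adams-Novikov $E_2$-page to $H^*(H_t)$. Let $b$ be the polynomial class in $H^2(H_t)$ attached to the primitive element $a^{q/p}$. In May's notation it is $b_{t,t-1}$. The argument has three steps:
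\begin{enumerate}
\item Find a family of subgroups that detects nilpotence over the moduli of formal groups.
\item Lift a power of $b$ to the Adams-Novikov $E_2$-page, and then to $\pi_{*,*}$.
\item Map a filtered model of the motivic sphere to an algebraic ring in which many $\tau$-multiples of the powers of $b$ are visibly non-zero.
\end{enumerate}
The obstructions in the last step lie in very few degrees, and we remove them by rescaling $\tau$.

\subsection{Relationship to earlier work}
Long differentials are known in the homotopy fixed point spectral sequences of Lubin-Tate spectra; see for example \cite{HaS}. As far as we know, Theorem \ref{thm:finite} was not previously known for any finite spectrum at any prime.

The best understood non-nilpotent element of $\pi_{*,*}$ is $\eta$ \cite{AM}, and $\tau\eta^4=0$. Krause \cite{K} constructed exotic self-maps of suitable finite motivic complexes. We need self-maps of the sphere itself.

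Palmieri \cite{P1} proved that a power of $h_{t,t-1}$ lifts to the cohomology of the mod $2$ Steenrod algebra, and he has recently obtained nilpotence and $F$-isomorphism theorems at odd primes \cite{P2}. This is the closest earlier work to steps (1) and (2), and we claim no novelty for what those steps say about the classical Steenrod algebra. The additional difficulty here comes from automorphisms of order $p$ at finite heights.

Several techniques are borrowed. Theorem \ref{thm:nil} is modeled on the detection theorems of \cite{SFB} and \cite{Be}. Its proof combines Serre's use of Steenrod operations \cite{Se} with the vanishing line step of \cite{DHS}. Lemma \ref{lem:theta} follows the construction of self-maps in \cite{HS} and \cite{P1}. Part (3) of Lemma \ref{lem:M} adapts the torsion bound from Adams operations in \cite[Section 2]{Bu}.

\subsection{Organization}
Sections \ref{sctn:nil}, \ref{sctn:E2}, and \ref{sctn:tau} carry out the three steps. In each one, the main argument comes first and the technical lemmas follow. Section \ref{sctn:tau} is independent of the other two. Section \ref{sctn:ANSS} proves the three theorems above.

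\subsection{Notation}
The prime $p$ is fixed, and $MU$ is $p$-local.
\begin{enumerate}
\item The \emph{weight} of an element of $MU_*$ or $MU_*MU$ is half of its degree. An Adams-Novikov class of filtration $f$ and weight $w$ lies in the stem $2w-f$.
\item $G=\Spec\F_p[c_1,c_2,\ldots]$ is the group of power series $x+c_1x^2+c_2x^3+\cdots$, with $c_i$ in weight $i$.
\item $L$ is $MU_*/p$. The Adams-Novikov $E_2$-page for the mod $p$ Moore spectrum is $H^*(G;L)$.
\item A \emph{finite complex} is a bounded complex of finite-dimensional representations, viewed in the derived category. Over a graded group it is assumed to be graded. The unit is $\one$. We omit shifts from the notation for maps.
\item $\Gamma$ is the filtered $E_\infty$-ring with $\Gamma^w=\Tot\tau_{\geq 2w}MU^{\wedge(\bullet+1)}$. We regard it as a graded algebra over $S[\tau]$, where the structure map $\tau$ has weight $-1$. We write $C\tau$ for $\Gamma/\tau$.
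\end{enumerate}

The ring $\pi_{*,*}C\tau$ is the Adams-Novikov $E_2$-page, and the $\tau$-Bockstein spectral sequence of $\Gamma$ is the Adams-Novikov spectral sequence. The groups $\pi_s\Gamma^w$ are finitely generated over $\Z_{(p)}$. Their $p$-completions are the motivic groups $\pi_{s,w}$, compatibly with products and with $\tau$ \cite{GIKR,Ps}. It therefore suffices to prove Theorem \ref{thm:main} for $\pi_{*,*}\Gamma$.

\section{Nilpotence in the cohomology of unipotent groups}\label{sctn:nil}

This section reduces questions of nilpotence to a short list of commutative subgroups.

\subsection{Elementary subgroups}
Here and in Section \ref{subsctn:nil-lemmas}, $G$ may be replaced by any affine group scheme over $\F_p$ whose coordinate ring is a connected graded Hopf algebra of finite type. A \emph{subgroup} is a closed subgroup scheme $H$ of $G_K$, for some algebraically closed field $K$. It need not be graded.

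A \emph{character} of $H$ is a homomorphism $\chi:H\to\Ga$, or equivalently an element of $H^1(H)$. We use the Steenrod operations of \cite{May}, for which $P^0\chi$ is the character $\chi^p$. To avoid confusion with cup powers, we denote this character by $F\chi$. Put $b(\chi)=\beta P^0\chi$ if $p$ is odd, and let $b(\chi)$ be the cup square of $\chi$ if $p=2$. Then $b$ is additive, and $b(c\chi)=c^pb(\chi)$ for $c\in K$.

\begin{defn}
A subgroup $E$ is \emph{elementary} if its characters generate $\cO(E)$.
\end{defn}

Such a group is commutative and annihilated by $p$. If $\{\chi_i\}$ is a basis of its characters, then $\cO(E)$ is isomorphic to $\bigotimes K[\chi_i]/(\chi_i^p)$ as a coalgebra. Thus $H^*(E)$ is polynomial on the $\chi_i$ when $p=2$. When $p$ is odd, it is exterior on the $\chi_i$ and polynomial on the $b(\chi_i)$.

We consider a homogeneous class $z\in H^*(G;R)$ in either of two situations:
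\begin{enumerate}
\item $R$ is a finite complex with a unital associative product. Put $R_n=R$.
\item $R$ is the tensor algebra on a finite complex $Y$, and $z\in H^*(G;Y)$. Put $R_n=Y^{\otimes n}$.
\end{enumerate}
In both cases $z^n$ lies in $H^*(G;R_n)$, and the weights of $R_n$ are bounded below by a linear function of $n$.

\begin{thm}\label{thm:nil}
Let $H$ be a subgroup. If $z$ is nilpotent on every elementary subgroup of $H$, over every algebraically closed extension field, then $z$ is nilpotent on $H$.
\end{thm}

\begin{proof}
Suppose that $z$ is not nilpotent on $H$. We may assume that $z$ is nilpotent on every proper subgroup of $H$ over every extension field. Indeed, pass repeatedly to a proper subgroup on which $z$ is not nilpotent, taking unions of fields and intersections of groups at limit ordinals. Cohomology commutes with these filtered colimits of Hopf algebras. The process stops at a countable ordinal, since $\cO(G)$ has countable dimension. We will show that this minimal $H$ is elementary.

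For a finite complex $Y$ over $H$, let $h(Y)$ be the colimit of the groups $H^*(H;R_n\otimes Y)$ under multiplication by $z$. Then $h(\one)\neq0$. Choose a basis $\chi_1,\chi_2,\ldots$ of the characters of $H$, and write $b_i=b(\chi_i)$. Starting with $Y_0=\one$, we construct scalars $a_i$ and finite complexes $Y_i$ with $h(Y_i)\neq0$.

As long as $b_i$ is not bijective on $h(Y_{i-1})$, put $a_i=0$ and $Y_i=Y_{i-1}\otimes\one/b_i$. The first time that $b_i$ is bijective, put $b_*=b_i$, $a_i=1$, and $Y_i=Y_{i-1}$. At every later stage, choose $a_i$ so that $b_i-a_ib_*$ is not bijective on $h(Y_{i-1})$, and put $Y_i=Y_{i-1}\otimes\one/(b_i-a_ib_*)$. The class $b_*$ remains bijective on $h(Y_i)$.

A suitable $a_i$ exists after enlarging $K$. If no element of $K$ works, then $h(Y_{i-1})$ is a vector space over $K(T)$, with $T$ acting as $b_i/b_*$. We then take $a_i$ transcendental in an extension $K'$, since $T-a_i$ is not a unit of $K(T)\otimes_KK'$.

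Replace $K$ by an algebraically closed field containing all of these extensions. Define a linear form $\ell$ on characters by $\ell(\chi_i)^p=a_i$. Each class that we have coned off acts nilpotently on all later $Y_i$. This has two consequences:
\begin{enumerate}
\item[(a)] every homogeneous polynomial relation among classes $b(\chi)$ in $H^*(H)$ is satisfied by the scalars $\ell(\chi)^p$.
\item[(b)] if $\chi\neq0$, then $\ell(F^j\chi)\neq0$ for some $j\geq0$.
\end{enumerate}
For (b), suppose otherwise. Given $k$, the classes $b(F^j\chi)$ with $j<k$ act nilpotently on some $Y_i$. Hence $h(Y_i\otimes\Kos_k)\neq0$, where $\Kos_k=\bigotimes_{j<k}\one/b(F^j\chi)$. This contradicts Lemma \ref{lem:Kos}, because $z$ is nilpotent on $\ker\chi$.

Lemma \ref{lem:Serre} now shows that $H$ is elementary.
\end{proof}

\subsection{Automorphisms of formal groups}
A \emph{test subgroup of height $n$} is an elementary subgroup of $G$ that fixes the Honda formal group law of height $n$, for $1\leq n\leq\infty$. When $n=\infty$, this is the additive law. Its automorphisms in $G$ are the series $x+\sum\xi_ix^{p^i}$.

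\begin{lemma}\label{lem:test}
A test subgroup $E$ of finite height is trivial or cyclic of order $p$. On a test subgroup $E$ of infinite height, $\xi_i^{p^i}=0$ for all $i$.
\end{lemma}

\begin{proof}
At finite height, $E$ is a commutative group of exponent $p$ in the units of a division algebra. This proves the first claim.

For the second claim, let $m(e)$ be the least $i$ such that $\xi_i^{p^e}\neq0$ on $E$, or $\infty$ if there is none. This function is non-decreasing, and we may assume that $m=m(0)$ is finite. Since $E$ is commutative,
\begin{equation}\label{eq:comm}
\sum_{0<j<n}\xi_{n-j}^{p^j}\otimes\xi_j=\sum_{0<j<n}\xi_j\otimes\xi_{n-j}^{p^j}.
\end{equation}
Reduce the first tensor factor modulo $\ker F^e$ and the second modulo $\ker F^f$. The left side first becomes non-zero at $n=m(f)+m(m(f)+e)$, where it has just one term. Comparing with the right side gives
\begin{equation}\label{eq:m}
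m(f)+m(m(f)+e)=m(e)+m(m(e)+f),
\end{equation}
where both sides may be infinite.

The coefficient of $x^{p^{pm}}$ in the $p$-fold iterate of $x+\sum\xi_ix^{p^i}$ is a power of $\xi_m$. Hence $\xi_m$ is nilpotent. Let $h$ be least with $\xi_m^{p^h}=0$. Equation \eqref{eq:comm} for $n=2m$ says that $\xi_m^{p^m}$ is a scalar multiple of $\xi_m$, so $h\leq m$.

With $(e,f)=(h,h-1)$, Equation \eqref{eq:m} gives $m+m(m+h)\geq m+1+m(m+h)$. Therefore $m(m+h)=\infty$. Now suppose that $\xi_i^{p^i}\neq0$, so that $m\leq m(i)\leq i<m+h$. Take $(e,f)=(i,i-m(i))$. Since $f<h$, the left side of \eqref{eq:m} is $m+m(m+i)=\infty$. The right side is $2m(i)$, which is finite.
\end{proof}

\begin{prop}\label{prop:test}
If $z$ is nilpotent on every test subgroup, then $z$ is nilpotent in $H^*(G;L\otimes R)$.
\end{prop}

\begin{proof}
Write $L_n=L/(v_1,\ldots,v_{n-1})$ for $1\leq n\leq\infty$. By Theorem \ref{thm:nil}, $z$ is nilpotent on the stabilizer of each Honda law. The change of rings theorems \cite[Sections 4.4, 6.1, 6.2]{R} identify cohomology with coefficients in $v_n^{-1}L_n$, or in $L_\infty$, with the cohomology of these stabilizers, after setting $v_n=1$ and extending scalars. Thus $z$ is nilpotent over each $v_n^{-1}L_n$ and over $L_\infty$.

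Since $L_\infty$ is the colimit of the $L_n$, the class $z$ is nilpotent over some $L_n$. If it is nilpotent over $L_{n+1}$, then over $L_n$ we have $z^a=v_nu$ and $v_n^cz^d=0$ for some $a$, $c$, $d$, and $u$. Hence $z^{ac+d}=0$ over $L_n$. Descending induction reaches $L_1=L$.
\end{proof}

\subsection{Nilpotence computations}\label{subsctn:nil-lemmas}

\begin{lemma}\label{lem:Kos}
Let $\chi$ be a character of $H$, and suppose that $z$ is nilpotent on $\ker\chi$. Then $z^n\otimes\id:\Kos_k\to R_n\otimes\Kos_k$ is zero over $H$ for some $k$ and $n$.
\end{lemma}

\begin{proof}
Replacing $z$ by a power, assume that it vanishes on $\ker\chi$. Let $O=\cO(\Ga)$, and let $I$ be the fiber of $\one\to O$. Over the image of $\chi$, the representation $O$ is injective, so its unit factors through $\cO(H/\ker\chi)$. By Shapiro's lemma, $z$ maps to zero in $H^*(H;R_1\otimes O)$.

We next restore the grading. Filter $\cO(H)$ by the images of the parts of $\cO(G_K)$ of weight at most $w$. The Rees algebra defines a flat graded group scheme $\widetilde H$ over $K[\lambda]$, with coordinate ring in non-negative weights. It has a graded map to $G$, and it becomes $H\times\Spec K[\lambda^{\pm1}]$ after inverting $\lambda$. The character $\chi$ gives a homogeneous character of $\widetilde H$ of positive weight. For some $a$, the class $\tilde z=\lambda^az$ maps to zero in $H^*(\widetilde H;R_1\otimes O)$. Therefore $\tilde z^n$ lifts to $R_n\otimes I^{\otimes n}$.

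The complex $\Kos_k$ is pulled back from $\Ga$. Over $\Ga$, it has a minimal injective resolution $J$ with $J^s=O\otimes H^s(\Ga;\Kos_k)$. Since $H^*(\Ga;\Kos_k)$ is the quotient of $H^*(\Ga)$ by the first $k$ classes $b(F^j\chi)$, the weights of $J^s$ are at least $p^ks-c$ for some constant $c$. Each map $I\otimes J^s\to J^s$ is zero. Hence $I^{\otimes n}\otimes\Kos_k\to\Kos_k$ factors through the subcomplex $J^{\geq n}$.

It follows that $\tilde z^n\otimes\id$ factors through $R_n\otimes J^{\geq n}$. The weight of $\tilde z^n$ and the lower bound for the weights of $R_n$ are linear in $n$, with slopes independent of $k$. Choose $k$ large and then $n$ large. The cobar complex that computes maps $\Kos_k\to R_n\otimes J^{\geq n}$ is then zero in the weight of $\tilde z^n$. Finally, set $\lambda=1$.
\end{proof}

\begin{lemma}\label{lem:Serre}
If a linear form $\ell$ on the characters of $H$ satisfies (a) and (b), then $H$ is elementary.
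\end{lemma}

\begin{proof}
Let $\cO(E)\subseteq\cO(H)$ be the subalgebra generated by the characters, and suppose that it is proper. Choose an element outside $\cO(E)$ of least coradical filtration. Its reduced coproduct is a $2$-cocycle for $E$. This cocycle is not a coboundary for $E$, since $\cO(E)$ contains all primitives. So $H^2(E)\to H^2(H)$ has a non-zero element $u$ in its kernel.

If $u=b(\chi)$, then applying $P^0$ repeatedly gives $b(F^j\chi)=0$ in $H^*(H)$ for all $j$. This contradicts (a) and (b). Otherwise $u=b(\chi)+\sum_i\chi_i\chi_i'$, for some characters with $\sum\chi_i\wedge\chi_i'\neq0$.

For odd $p$, apply $\beta P^{p^{n-1}}\cdots P^pP^1\beta P^0$ to $u$. For $p=2$, apply $\Sq^{2^{n-1}}\cdots\Sq^2\Sq^1$ and square the result. Then apply $(P^0)^j$. By the Cartan formula, we obtain
\[
\sum_i\Big(b(F^j\chi_i)^{p^n}\,b(F^{j+n}\chi_i')-b(F^j\chi_i')^{p^n}\,b(F^{j+n}\chi_i)\Big)=0
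\]
in $H^*(H)$, for all $j\geq0$ and $n\geq1$.

Define linear forms $\ell_j(\chi)=\ell(F^j\chi)^{1/p^j}$. By (a), the displayed relation implies that $\ell_j\wedge\ell_{j+n}$ vanishes on $\sum\chi_i\wedge\chi_i'$. By (b), the forms $\ell_j$ span the dual of any finite-dimensional space of characters. Hence $\sum\chi_i\wedge\chi_i'=0$, which is a contradiction.
\end{proof}

\section{Non-nilpotent elements of the Adams-Novikov $E_2$-page}\label{sctn:E2}

The goal of this section is to lift a power of $b$. Fix $t\geq2$ and $q=p^t$. Consider the quotients $G\to\widetilde Q\to Q$ given by
\[
\cO(\widetilde Q)=\F_p\big[c_1^{q/p},\ldots,c_{q-2}^{q/p},c_{q-1}^{q/p}\big],\qquad
\cO(Q)=\F_p\big[c_1^{q/p},\ldots,c_{q-2}^{q/p},c_{q-1}^{q}\big].
\]
The kernel of $\widetilde Q\to Q$ is a central copy of $\alpha_p$, with coordinate $\chi=c_{q-1}^{q/p}$. Put $b=b(\chi)$, which has weight $q(q-1)$.

By Lemma \ref{lem:test}, every test subgroup of infinite height maps into this $\alpha_p$, with $\chi=\xi_t^{q/p}$. So $b$ is defined on each such subgroup. This includes $H_t$.

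\subsection{The construction}
For a vector space $V$, let $\St_j(V)$ be the $j$th Steinberg representation of $GL(V)$. Its dimension is a power of $p$. It is projective over the $j$th Frobenius kernel of $SL(V)$ \cite[II.10.2]{J}, and over the finite group of $\F_{p^j}$-points of $SL(V)$ \cite[Chapter 9]{Hu}. It is therefore free over every unipotent subgroup of the $j$th Frobenius kernel of $GL(V)$. By the Jordan normal form, it is also free over every cyclic subgroup of order $p$.

Choose a faithful finite-dimensional graded representation $V'$ of $Q$, and choose $j$ with $p^j>q(q-1)$. Put $W=\St_j(V')$.

\begin{prop}\label{prop:modp}
For some $N\geq1$, there is a homogeneous class $\bar x\in H^{2N}(G;L)$ that restricts to $b^N$ on every test subgroup of infinite height.
\end{prop}

\begin{proof}
Let $Y_1=\End W$, and let $Y_2$ be the algebra of Lemma \ref{lem:Gr}. Let $f_i:F_i\to\one$ be the fiber of the unit of $Y_i$.

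Test subgroups of infinite height act trivially on $W$, so $f_1$ vanishes on them. By Lemma \ref{lem:Gr}, $f_2$ vanishes on test subgroups of finite height. Proposition \ref{prop:test} gives an $n$ such that $g_1\otimes g_2$ is zero after tensoring with $L$, where $g_i=f_i^{\otimes n}$.

Let $C$, $C'$, and $C_2$ be the cofibers of $g_1$, $g_1\otimes g_1$, and $g_2$. The complex $C'$ belongs to the thick tensor ideal of finite $Q$-complexes generated by $W$. Let $\theta\in H^{2N}(\widetilde Q;\End C')$ be the self-map given by Lemma \ref{lem:theta}. We claim that $\theta\otimes1$ is nilpotent in $H^*(E;\End C'\otimes Y_2)$ for each test subgroup $E$. There are three cases.
\begin{enumerate}
\item If $E$ has infinite height, then $\theta$ restricts to $b^N$, and Lemma \ref{lem:Gr} applies.
\item If $E$ has finite height and trivial image in $Q$, then its image in $\widetilde Q$ is trivial, because $E$ is reduced. So $\theta$ restricts to zero.
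\item If $E$ has finite height and non-trivial image in $Q$, then $W$ is free over $E$. So $H^*(E;\End C')$ is bounded.
\end{enumerate}

From now on, tensor everything with $L$ and work in the derived category of graded $G$-equivariant $L$-modules. By Proposition \ref{prop:test}, $\theta$ acts nilpotently on $C'\otimes Y_2$. Since $C_2$ is built from finitely many complexes $F_2^{\otimes i}\otimes Y_2$, some $\theta^m$ acts as zero on $C'\otimes C_2$.

Let $\iota:\one\to C$, $\iota':\one\to C'$, and $\pi:C'\to C$ be the canonical maps. The map $\theta^m\iota'$ becomes zero in $C'\otimes C_2$, so it factors through $\id\otimes g_2$. The composite of $\pi\theta^m\iota'$ with the boundary $C\to\Sigma F_1^{\otimes n}$ therefore factors through $\id\otimes g_1\otimes g_2=0$. Hence $\pi\theta^m\iota'=\iota\bar x$ for some $\bar x$ in $H^{2Nm}(G;L)$.

Specialize to the additive law, and restrict to a test subgroup of infinite height. The last equation becomes $\iota b^{Nm}=\iota\bar x$. Here $\iota$ is split injective because $g_1=0$, so $\bar x=b^{Nm}$.
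\end{proof}

To pass to homotopy, we use the following vanishing lines. The first is due to J.~Smith. The second follows from the first and the thick subcategory theorem, because vanishing lines at a finite page are generic \cite{HPS}. See \cite[Section 3]{Mat} for an account.

\begin{thm}\label{thm:lines}
Let $\delta>0$.
\begin{enumerate}
\item There is a non-zero finite $p$-local spectrum $Z$ with even cells whose Adams-Novikov $E_2$-page vanishes above a line of slope $\delta$.
\item Some finite page of the Adams-Novikov spectral sequence for the $p$-local sphere vanishes above a line of slope $\delta$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:omega}
There is a $\tau$-power torsion element $\omega_t$ of $\pi_{*,*}\Gamma$ whose image in $\pi_{*,*}C\tau$ restricts to a positive power of $b$ on $H_t$.
\end{prop}

\begin{proof}
Choose $\delta$ smaller than the ratio of the filtration of $\bar x$ to its stem. The $E_2$-page for $Z\wedge DZ$ has a vanishing line of slope $\delta$, and the composite $S\to Z\wedge DZ\to S$ has non-zero degree. So a fixed power of $p$ annihilates the $E_2$-page for the sphere above a line of slope $\delta$.

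By the Leibniz rule for Bocksteins, $\bar x^{p^k}$ lifts to coefficients in $MU_*/p^{k+1}$. Its integral Bockstein is thus divisible by $p^k$, and is zero for large $k$. Let $x$ be an integral lift of this power of $\bar x$.

All differentials take values in $p$-power torsion groups. By the Leibniz rule again, high $p$-power powers of $x$ survive to the page in part (2) of Theorem \ref{thm:lines}. They eventually lie above the vanishing line, so some power of $x$ is a boundary. Boundaries in the $\tau$-Bockstein spectral sequence are reductions of $\tau$-power torsion elements.
\end{proof}

\subsection{Self-map computations}

\begin{lemma}\label{lem:theta}
Let $C'$ belong to the thick tensor ideal of finite $Q$-complexes generated by $W$. For some $N\geq1$, there is a homogeneous $\theta\in H^{2N}(\widetilde Q;\End C')$ that restricts to $b^N\cdot\id$ on $\alpha_p$.
\end{lemma}

\begin{proof}
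Let $Q_j$ be the $j$th Frobenius kernel of $Q$. For a finite-dimensional representation $U$, we have $H^s(Q;W\otimes U)=H^s(Q/Q_j;(W\otimes U)^{Q_j})$. The augmentation ideal of $\cO(Q/Q_j)$ lies in weights at least $p^j$. Hence this group lies in weights at least $p^js-c$, for some constant $c$. Such a bound passes to cofibers and retracts, so it holds for $Y=\End C'$.

Let $w$ be the weight of $b$. The group $H^u(\alpha_p)$ is one-dimensional, of weight at least $(u-1)w/2$. Since $p^j>w/2$, there is an $s_0$ such that
\[
H^s(Q;Y)\otimes H^{2N+1-s}(\alpha_p)
\]
is zero in weight $Nw$, for all $s>s_0$ and all $N$. We also take $s_0$ larger than the top cohomological degree of $Y$.

Let $B=R\Gamma(\alpha_p;\F_p)$, regarded as a complex of $Q$-representations. If $N$ is a large power of $p$, the Leibniz rule shows that $b^N$ survives to the $E_{s_0+1}$-page of the Lyndon-Hochschild-Serre spectral sequence. So $b^N$ is the image of a class $\tilde b\in H^{2N}(Q;\tau^{>2N-s_0}B)$.

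The obstruction to lifting $\tilde b\otimes\id$ to $H^{2N}(Q;B\otimes Y)=H^{2N}(\widetilde Q;Y)$ vanishes by the choice of $s_0$. On $\alpha_p$, a lift differs from $b^N\cdot\id$ by terms involving the cohomology of the complex $Y$ in degrees at least $s_0$. These terms are zero.
\end{proof}

\begin{lemma}\label{lem:Gr}
There is a finite $G$-complex $Y_2$ with a unital associative product such that:
\begin{enumerate}
\item its unit is split injective on every test subgroup of finite height.
\item $b$ is nilpotent in $H^*(E;Y_2)$ for every test subgroup $E$ of infinite height.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_0=x\F_p[x]/(x^{q+1})$ and $V=\St_t(V_0)$. Let $X$ be the Grassmannian of subspaces of $V$ of dimension $(\dim V)/p$, with tautological bundle $\mathcal S$. Put
\[
\mathcal A=\End\St_t(\mathcal S),\qquad Y_2=R\Gamma(X;\mathcal A).
\]
This is a finite complex because $X$ is projective.

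A cyclic group of order $p$ fixes a subspace $S_0$ of dimension $(\dim V)/p$ pointwise. Restriction to the fiber at $S_0$ maps $Y_2$ to a non-zero algebra with trivial action. This proves (1).

For (2), replace $E$ by its image in $GL(V_0)$, on which $\chi$ is still defined. By Lemma \ref{lem:test}, $E$ now lies in the $t$th Frobenius kernel.

First consider a geometric point $S_0$ of $X$. Let $E'$ be its stabilizer in $E$, and let $E''$ be the kernel of the action of $E'$ on $S_0$. Since $V$ is free over $E''$,
\[
(\dim V)/p\leq\dim V^{E''}=(\dim V)/|E''|.
\]
So $E''$ has order at most $p$. As $t\geq2$, the character $\chi=\xi_t^{q/p}$ vanishes on $E''$. Thus $b$ is inflated from $E'/E''$, over which $\St_t(S_0)$ is free. Therefore $b$ is zero in $H^*(E';\mathcal A_{S_0})$.

It remains to pass from points to $X$. Every open subset of $X$ is $E$-stable. By Mayer-Vietoris, it suffices to prove nilpotence in $H^*(E;B)$, where $B$ is the algebra of sections of $\mathcal A$ on an affine open $\Spec A$. The subring $A_0=A^q$ is invariant, and $B$ is finite and flat over $A_0$ because $X$ is smooth.

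A geometric fiber of $\Spec A\to\Spec A_0$ is a nilpotent thickening of an orbit $E/E'$. By the pointwise calculation and Shapiro's lemma, $b$ is nilpotent on every geometric fiber of $B$ over $A_0$.

Suppose that $b$ is not nilpotent on $B$. Choose an ideal $\mathfrak a$ of $A_0$ that is maximal such that $b$ is not nilpotent on $B/\mathfrak aB$. The exact sequences
\[
0\to B/(\mathfrak a:f)B\xrightarrow{f}B/\mathfrak aB\to B/(\mathfrak a,f)B\to0
\]
show that $\mathfrak a$ is prime. Nilpotence on the fiber at $\mathfrak a$ gives $fb^n=0$ in $H^*(E;B/\mathfrak aB)$ for some $f\notin\mathfrak a$. By maximality, some $b^m$ is divisible by $f$. Then $b^{n+m}=0$, which is a contradiction.
\end{proof}

\section{Multiplication by $\tau$}\label{sctn:tau}

In this section, we show that any lift of a power of $b$ supports many multiplications by $\tau$. We continue to write $q=p^t$.

\subsection{An algebraic target}
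We identify a graded commutative ring with the graded $E_\infty$-ring whose weight $w$ part is concentrated in $\pi_{2w}$. This shearing is symmetric monoidal on graded $\Z$-modules \cite[Section 3.3]{Rak}. Totalizing a cosimplicial ring makes the cobar complex of any graded Hopf algebroid into a graded $E_\infty$-ring. In particular, $C\tau$ is the cobar complex of $MU_*MU$, or equivalently of $BP_*BP$.

Let $\Lambda=\F_p[\ep^c:c\in\mathbb Q_{\geq0}]$, in weight $0$. Let $D=\Lambda[y]/(y^q)$, with $y$ in weight $q-1$. The group $H_t=\Spec\F_p[a]/(a^q)$ acts on $D$ by $y\mapsto y+\ep a$. Define
\[
M=C^*(H_t;D)[b^{-1}].
\]
Restriction to $H_t$ gives a map $C\tau\to M$ of graded $E_\infty$-rings. A class of $M$ of weight $w$ and cohomological degree $u$ lies in $\pi_{2w-u}$.

\begin{lemma}\label{lem:M}
The ring $M$ is concentrated in weights divisible by $q-1$. Moreover:
\begin{enumerate}
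\item a non-zero class of weight $n(q-1)$ and cohomological degree $u$ satisfies $n<q(u+2)/2$.
\item $\ep^cb^N$ is non-zero for all $N$ and all $c<q/p$.
\item if $n$ has $p$-adic valuation $m<t$, then $\ep^{p^m}$ annihilates all classes of weight $n(q-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $H^*(H_t)$ has generators with $(u,n)=(1,p^j)$ and $(2,p^{j+1})$ for $0\leq j<t$. They all satisfy $n\leq qu/2$, with equality for $b$. Filtering $D$ by degree in $y$ gives (1).

For (2), let $\partial$ be the element dual to $a^{q/p}$ in the dual algebra of $\cO(H_t)$. It generates a subalgebra $\F_p[\partial]/(\partial^p)$, on which all powers of $b$ are non-zero. Since $\partial y^i=\binom{i}{q/p}\ep^{q/p}y^{i-q/p}$, this subalgebra acts trivially on $D/\ep^{q/p}$. So $\ep^cb^N$ is non-zero in its cohomology with these coefficients, for every $N\geq0$.

For (3), adjoin a variable $\eta$ and put $\gamma=1+\ep\eta$. The formula $(y,a)\mapsto(\gamma y,\gamma a)$ defines an endofunctor of the action groupoid of $H_t$ on $\Spec D$. It acts by $\gamma^n$ in weight $n(q-1)$. It is naturally isomorphic to the identity by the arrow $a=\eta y$ from $y$ to $\gamma y$. Hence $\gamma^n-1$ annihilates this weight of $H^*(H_t;D)[\eta]$. The coefficient of $\eta^{p^m}$ is $\binom{n}{p^m}\ep^{p^m}$, and the binomial coefficient is a unit. Multiplication by $b$ changes $n$ by $q$, so it preserves the valuation. The conclusion therefore passes to $M$.
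\end{proof}

Let $\mu$ have weight $-1$ and homotopy degree $0$. For rational $c\geq0$ and $k\geq1$, define
\[
T_{c,k}=M\otimes_\Lambda\Lambda[\mu]/(\mu^k).
\]
We make this an $E_\infty$-algebra over $S[\tau]$ by sending $\tau$ to the element $\ep^c\mu$ of the discrete ring $\Lambda[\mu]/(\mu^k)$.

\begin{prop}\label{prop:map}
Let $0\leq r\leq q/10$. For some $c<10/p$, the map $\Gamma\to C\tau\to M$ lifts to a map $\phi:\Gamma\to T_{c,r+1}$ of graded $E_\infty$-algebras over $S[\tau]$.
\end{prop}

\begin{proof}
Start with $T_{0,1}=M$. Suppose that we have a lift $\phi_k:\Gamma\to T_{c,k}$, where $k\leq r$. The map $T_{c,k+1}\to T_{c,k}$ is a square-zero extension by $\mu^kM$. By \cite[Section 7.4.1]{Lu} and base change, the obstruction to lifting $\phi_k$ is an element $o(\phi_k)$ of
\[
O_k=\pi_{-1}\Hom_{C\tau}(\LL_{C\tau},\mu^kM).
\]
Here $\LL_{C\tau}$ is the $E_\infty$ cotangent complex of $C\tau$ over the sphere spectrum, and $\Hom$ is the spectrum of weight-preserving maps.

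Consider the substitution $\rho:\mu\mapsto\ep^{2/k}\mu$. It defines a map of square-zero extensions of discrete $\Lambda[\tau]$-algebras, and hence a map from the extension $T_{c,k+1}\to T_{c,k}$ to the extension $T_{c+2/k,k+1}\to T_{c+2/k,k}$. It is the identity modulo $\mu$, and it is multiplication by $\ep^2$ on $\mu^kM$. Therefore $o(\rho\phi_k)=\ep^2o(\phi_k)$.

Lemma \ref{lem:obstruction} says that $\ep^2O_k=0$. So we can always continue, at the cost of increasing $c$ by $2/k$ when $O_k\neq0$. The same lemma lists the possible values of $k$. For odd $p$, the total cost is at most
\[
\sum_{j\geq1}\frac2{p^j-1}\leq\frac{2p}{(p-1)^2}<\frac{10}p.
\]
For $p=2$, it is at most
\[
\sum_{j\geq1}\frac2{2^j-1}+\sum_{j\geq2}\frac2{2^j-2}=3\sum_{j\geq1}\frac1{2^j-1}<5.\qedhere
\]
\end{proof}

\subsection{Obstruction computations}\label{subsctn:cells}
The ring $C\tau$ lies in non-negative weights, and its weight $0$ part is $\Z_{(p)}$. For a $C\tau$-module $P$ in non-negative weights, write $\ol P=P\otimes_{C\tau}\Z_{(p)}$. By successively coning off the lowest weight, we obtain an exhaustive increasing filtration of $P$ with quotients $C\tau\otimes_{\Z_{(p)}}\ol P_d$. We call $\ol P_d$ the \emph{cells of weight $d$}.

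\begin{lemma}\label{lem:cells}
The cells of $\LL_{C\tau}$ of weight $d>0$ vanish unless $d=p^j(p^i-1)$ with $j\geq0$ and $i\geq1$. In that case, their homotopy lies in degrees at least $2d+2p^j-3$.
\end{lemma}

\begin{proof}
For a polynomial ring $\Z_{(p)}[z]$, let $\Theta(z)$ be the fiber at $z=0$ of its $E_\infty$ cotangent complex over $\Z_{(p)}$. It is the stabilization of the iterated bar constructions \cite{BM}. Before shearing, the polynomial degree $n$ part of the $m$-fold bar construction is the reduced chain complex of $(S^m)^{\wedge n}/\Sigma_n$. So the degree $n$ part of $\Theta(z)$ is the $p$-local chain complex of the quotient $SP^n/SP^{n-1}$ of symmetric powers of the sphere spectrum. By Nakaoka's calculation \cite{N}, this vanishes unless $n=p^j$, and then its homology lies in degrees at least $2p^j-2$.

The natural map $BP_*\otimes_{C\tau}C^*(U)\to U$ is an equivalence for the comodule $U=BP_*$, where $C^*$ denotes the cobar complex. This property is preserved by shifts, extensions, and filtered colimits. Taking $U=BP_*BP$ gives $BP_*\otimes_{C\tau}BP_*\simeq BP_*BP$. Transitivity and base change for $\Z_{(p)}\to C\tau\to BP_*$ now give a fiber sequence
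\[
\ol{\LL}_{C\tau/\Z_{(p)}}\to\bigoplus_{i\geq1}\Theta(v_i)\to\bigoplus_{i\geq1}\Theta(t_i).
\]
Both $v_i$ and $t_i$ have weight $p^i-1$. Shearing raises degrees by $2d$, and taking the fiber lowers connectivity by at most one. Finally, working over the sphere instead of $\Z_{(p)}$ only adds cells of weight $0$.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $1\leq k\leq q/10$. Then $\ep^2O_k=0$. Moreover, $O_k=0$ unless $k=p^j-1$, or $p=2$ and $k=2^j-2$.
\end{lemma}

\begin{proof}
Filter $\LL_{C\tau}$ by its cells. The weight $d$ part of $\mu^kM$ is $M_{d+k}$. So the cells of weight $d$ contribute a subquotient of
\begin{equation}\label{eq:cells}
\prod_s\Hom_{\F_p}\big(\pi_s(\ol{\LL}_d/p),\,\pi_{s-1}M_{d+k}\big).
\end{equation}
Suppose that this group is non-zero. Then $d+k=n(q-1)$ with $n\geq1$. In particular $d>0$, so $d=p^j(p^i-1)$.

The relevant classes of $M$ have cohomological degree $u$ with $2(d+k)-u=s-1$. Lemma \ref{lem:cells} gives
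\[
u\leq2k-2p^j+4.
\]
Part (1) of Lemma \ref{lem:M} gives $u\geq-1$, and therefore $p^j\leq k+2$.

Write $i+j=m+lt$ with $0\leq m<t$. Then $d+k$ is congruent to $p^m-p^j+k$ modulo $q-1$. This last integer lies between $-1$ and $q/p+k-1<q-1$, so it must be zero. Hence
\[
k=p^j-p^m,\qquad p^m\leq2,\qquad n=p^m(1+q+\cdots+q^{l-1}).
\]
Now $u\leq4-2p^m$, and part (1) of Lemma \ref{lem:M} gives $n<(3-p^m)q$. The remaining possibilities appear in Table \ref{tab:obstruction}. Its last column comes from part (3) of Lemma \ref{lem:M}.

\begin{table}[ht]
\caption{Possible contributions to $O_k$}\label{tab:obstruction}
\begin{tabular}{lllll}
\toprule
$p$ & $k$ & $d$ & $n$ & annihilated by\\
\midrule
any & $p^j-1$ & $q-p^j$ & $1$ & $\ep$\\
any & $p^j-1$ & $q^2-p^j$ & $q+1$ & $\ep$\\
$2$ & $2^j-2$ & $2q-2^j$ & $2$ & $\ep^2$\\
\bottomrule
\end{tabular}
\end{table}

The same inequalities hold with $\pi_{s-1}$ replaced by $\pi_s$ in \eqref{eq:cells}. Thus only finitely many weights contribute to $\pi_0$ of the mapping spectrum, and there is no $\lim^1$ term. For a given $k$, either the first two rows or the last row can occur, but not both. So $\ep^2$ annihilates $O_k$.
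\end{proof}

\section{Torsion and differentials}\label{sctn:ANSS}

We now assemble the results of Sections \ref{sctn:E2} and \ref{sctn:tau}.

\subsection{The sphere}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega_t$ be the element of Proposition \ref{prop:omega}, and suppose that its reduction restricts to $b^N$. It has the stated degree, and it satisfies (1). For $r\leq q/10$, let $\phi$ be the map of Proposition \ref{prop:map}. Since $\phi(\omega_t)\equiv b^N$ modulo $\mu$,
\[
\phi(\tau^r\omega_t^n)=\ep^{cr}\mu^rb^{Nn}
\quad\text{in}\quad(\pi_{*,*}M)[\mu]/(\mu^{r+1}).
\]
We have $cr<q/p$, so this is non-zero by part (2) of Lemma \ref{lem:M}. This proves (2).

For the last claim, fix $r\geq1$ and choose $t$ with $q\geq10r$. Each $\omega_t^n$ has a $\tau$-power multiple of $\tau$-order exactly $r$.
\end{proof}

\subsection{Finite spectra}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
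After a shift, assume that the lowest non-zero homotopy group of $X$ is $\pi_0X$. Choose $\iota\in\pi_0X$ that is non-zero in $H_0(X;\F_p)$. The spectral sequence of the tower $\Tot\tau_{\geq n}(X\wedge MU^{\wedge(\bullet+1)})$ is the Adams-Novikov spectral sequence for $X$, from the $E_2$-page onward. Its even terms form a $\Gamma$-module $\Gamma X$, and $\iota$ belongs to $\pi_{0,0}\Gamma X$.

The comodule $BP_*X$ is finitely presented. It has a finite filtration whose quotients are non-negative shifts of comodules $BP_*/(p,v_1,\ldots,v_{n-1})$, including $BP_*$ itself \cite{La}. Koszul resolutions then show that the cells of $\Gamma X/\tau$ lie in some finite range $0\leq d\leq d_0$ of weights.

Fix $r$, and choose $t$ so that $r\leq q/10$ and $d_0+r<q-1$. Let $\phi$ be as in Proposition \ref{prop:map}. A homomorphism $H_0X\to\F_p$ sending $\iota$ to $1$ defines a map from the weight $0$ cells of $\Gamma X/\tau$ to $M$. It extends to a $C\tau$-module map $\Gamma X/\tau\to M$, because $M_d=0$ for $0<d\leq d_0$.

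We lift this map successively to $\Gamma$-module maps $\Gamma X\to T_{c,k+1}$ for $1\leq k\leq r$. The obstructions lie in $\pi_{-1}\Hom_{C\tau}(\Gamma X/\tau,\mu^kM)$. These groups vanish because $M_{d+k}=0$ for $0\leq d\leq d_0$. The final lift takes $\tau^r\omega_t\iota$ to $\ep^{cr}\mu^rb^N\neq0$. Hence $\omega_t\iota$ has finite $\tau$-order greater than $r$.

The tower is complete, and each stem of the $E_2$-page occupies finitely many filtrations. So the homotopy groups of the tower in each stem are eventually zero. If the spectral sequence degenerated at a finite page, a fixed power of $\tau$ would therefore annihilate all $\tau$-power torsion. Since $r$ was arbitrary, it does not degenerate.
\end{proof}

\subsection{The cohomology of the motivic Steenrod algebra}
Let $p=2$. Recall from \cite[Chapter 2]{I} that the dual motivic Steenrod algebra is
\[
A_{*,*}=\F_2[\tau][\tau_0,\tau_1,\ldots,\xi_1,\xi_2,\ldots]/(\tau_i^2=\tau\xi_{i+1}).
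\]
The reduced coproducts of $\tau_k$ and $\xi_k$ are $\sum_{0\leq i<k}\xi_{k-i}^{2^i}\otimes\tau_i$ and $\sum_{0<i<k}\xi_{k-i}^{2^i}\otimes\xi_i$.

\begin{proof}[Proof of Theorem \ref{thm:Ext}]
Restrict the class $\bar x$ of Proposition \ref{prop:modp} to the stabilizer of the additive law. This gives a class $x'$ in the cohomology of $\F_2[\xi_1,\xi_2,\ldots]$. Let $x''$ be its image in the cohomology of $A_{*,*}$.

After setting $\tau=1$, the inclusion of $\F_2[\xi_1,\xi_2,\ldots]$ becomes the Frobenius of the classical dual Steenrod algebra, and $x''$ becomes $\Sq^0x'$. On each elementary subgroup, $\Sq^0x'$ restricts to $b(\xi_t^q)^N=0$. Theorem \ref{thm:nil}, applied to $\Spec\F_2[\xi_1,\xi_2,\ldots]$, shows that $\Sq^0x'$ is nilpotent. So a power of $x''$ is $\tau$-power torsion.

Let $H'=\Spec\F_2[s]/(s^{2q})$ act on $\F_2[\ep,y]$ by $y\mapsto y+\ep s$. The formulas
\[
\tau\mapsto\ep^2,\qquad\xi_t\mapsto s^2,\qquad\tau_{t-1}\mapsto\ep s,\qquad\tau_{2t-1}\mapsto s^q(y+\ep s),
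\]
with all other generators sent to zero, define a map from $A_{*,*}$ to the Hopf algebroid of this action. The only substantial check is the coproduct of $\tau_{2t-1}$, which is the identity
\[
(s+s')^q(y+\ep s+\ep s')=s^q(y+\ep s)+s'^q(y+\ep s+\ep s')+s^q\cdot\ep s'.
\]
This map takes $\tau^r(x'')^n$ to $\ep^{2r}b(s^q)^{Nn}$. The element dual to $s^q$ acts as zero on $\F_2[\ep,y]/(\ep^q)$. As in part (2) of Lemma \ref{lem:M}, it follows that the image is non-zero whenever $2r<q$.
\end{proof}

\end{document}
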